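# Asymptotic Completeness for Planar Particles in a Magnetic Field in the Presence of a Neutral Cluster

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asymptotic completeness is proved for any number of quantum particles in the plane, in a constant perpendicular magnetic field, below the energy at which two neutral clusters can separate. This energy is infinite for every planar atom or ion, in particular for an exciton among arbitrarily many electrons, so for these systems the result holds at all energies. The Coulomb interaction is allowed, and nothing is assumed about the dispersion laws of the neutral clusters. In the same energy range there is no singular continuous spectrum, and the eigenvalues accumulate only at a closed countable set.

## 1 Introduction

A bound cluster with nonzero charge cannot travel across a constant magnetic field. A neutral cluster can, and its kinetic energy is then a non-quadratic function of its momentum which is not known explicitly [1]. This is the main obstacle in $N$-body magnetic scattering theory.

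Gérard and Łaba proved asymptotic completeness in $\mathbb R^3$ for systems without proper neutral subsystems [2, 3]. They also treated three particles with a neutral pair, under regularity assumptions on the dispersion laws [4]. See [5] and [6, §4.3] for accounts of this theory. Adachi treated one charged particle interacting with neutral particles [7, 8]. We know of no published completeness theorem, in two or three dimensions, for more than three charged particles with a proper neutral subsystem.

Here we study the planar problem, which describes electrons and holes in a quantum well in a magnetic field. The picture used in physics (see [9] for two electrons and a hole) is the following. Charged clusters stay in place, and the continuous spectrum consists of states in which a bound neutral cluster, for instance an exciton, moves to infinity. To justify it one must exclude that the neutral cluster bounces forever among the charged particles. These may be arbitrarily far from each other, they drift under their mutual forces, and they exchange particles with the neutral cluster at each collision.

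We prove this picture for all $N$, as long as the charges or the energy allow only one neutral cluster to be separated at a time. Scattering with two separate neutral clusters is not treated.

The model is as follows. The particles have masses $m_j>0$, charges $q_j\in\mathbb R$ and positions $x_j\in\mathbb R^2$. With $x^\perp=(-x^2,x^1)$, the Hamiltonian in $\mathcal H=L^2(\mathbb R^{2N})$ is
$$H=\sum_{j=1}^N\frac{\pi_j^2}{2m_j}+\sum_{i<j}V_{ij}(x_i-x_j),\qquad \pi_j=-i\nabla_j-\frac{q_j}{2}x_j^\perp. \tag{1.1}$$
A *cluster* is a nonempty set $b\subset\{1,\dots,N\}$. It is *neutral* if $q_b=\sum_{j\in b}q_j=0$, and *charged* otherwise. We assume that for some $\mu\in(1/2,1]$:

1. *The $V_{ij}=V_{ji}$ are real, radial and in $L^p_{\rm loc}$ for some $p>1$. For $|x|\ge1$ they are smooth and*
$$|\partial^\beta V_{ij}(x)|\le C_\beta|x|^{-\mu-|\beta|}\quad\text{for all }\beta. \tag{1.2}$$
2. *For every neutral cluster $a$ and every $j\notin a$,*
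$$\Big|\sum_{i\in a}V_{ij}(x)\Big|\le C|x|^{-1-\mu},\qquad |x|\ge1. \tag{1.3}$$

Examples are the Coulomb potentials $q_iq_j/|x|$, the bilayer potentials $q_iq_j(|x|^2+d_{ij}^2)^{-1/2}$ and arbitrary Yukawa potentials.

Let $\mathcal Q=\{u\in\mathcal H:\pi_ju\in\mathcal H\text{ for all }j\}$, with its natural norm. The diamagnetic and Gagliardo–Nirenberg inequalities give
$$\big\||V_{ij}|^{1/2}u\big\|\le C\|u\|^{\vartheta}\|u\|_{\mathcal Q}^{1-\vartheta},\qquad\vartheta=1-1/p. \tag{1.4}$$
Thus $H$ is self-adjoint and bounded below, with form domain $\mathcal Q$.

Let $H^b$ be the Hamiltonian of the cluster $b$ alone. For a partition $\mathcal A$ into clusters put $H_{\mathcal A}=\sum_{b\in\mathcal A}H^b$. Define
$$\Sigma_k(b)=\min\{\inf\operatorname{spec}H_{\mathcal A}:\ \mathcal A\text{ a partition of }b\text{ with at least }k\text{ neutral clusters}\}. \tag{1.5}$$
The trivial partition is allowed, and $\min\emptyset=+\infty$. We write $\Sigma$ for $\Sigma_2$ of the whole system. For a neutral cluster $a$ with complement $S$ put
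$$H_a=H^a+H^S,\qquad \mathcal H_a=\operatorname{Ran}\,P_c(H^a)\,1_{(-\infty,\Sigma)}(H_a).$$
Here $P_c$ is the projection on the continuous subspace, and $H_a=H$ if $S=\emptyset$.

**Theorem 1.1.** *Assume conditions 1 and 2.*

*1) The operator $H$ has no singular continuous spectrum in $(-\infty,\Sigma)$. There is a countable set $\mathcal T$, closed in $(-\infty,\Sigma)$, which contains all accumulation points of the eigenvalues of $H$ in this interval.*

*2) For every neutral cluster $a$, the wave operators*
$$\Omega_a^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_a}$$
*exist on $\mathcal H_a$. For each sign their ranges are mutually orthogonal, and*
$$\operatorname{Ran}\,P_c(H)\,1_{(-\infty,\Sigma)}(H)=\bigoplus_{a\ {\rm neutral}}\operatorname{Ran}\Omega_a^\pm. \tag{1.6}$$

**Remark 1.2.** If there are no two disjoint neutral clusters, then $\Sigma=+\infty$ and (1.6) is asymptotic completeness at all energies. This covers:

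- one positive particle with any number of negative ones;
- all positive diatomic ions;
- any three charged particles.

The theorem also has content when $\Sigma$ is finite. For two holes and three electrons it covers the scattering of an exciton on a bound trion, up to the energy at which the trion can break into an exciton and an electron.

The proof shows that $\mathcal H_a$ is spanned by products of a moving bound state of $a$ and an eigenvector of $H^S$.

## 2 Outline of the proof

We argue by induction on $N$. The case $N=1$ is elementary.

Put $e(b)=\inf\operatorname{spec}H^b$. Moving trial states apart by magnetic translations gives $e(b)\le\inf\operatorname{spec}H_{\mathcal A}$ for every partition $\mathcal A$ of $b$. If $b$ is the disjoint union of $b'$ and $b''$, then by definition
$$\Sigma_2(b)\le\Sigma_2(b')+e(b''),\qquad \Sigma_2(b)\le e(b')+\Sigma_1(b'')\ \text{ if }b'\text{ is neutral}. \tag{2.1}$$

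The induction constructs, for each cluster, countable sets $\mathcal T(b)\subset\mathcal E(b)$ which are closed subsets of $[e(b),\Sigma_2(b))$. The set $\mathcal E(b)$ contains all eigenvalues of $H^b$ below $\Sigma_2(b)$.

The *threshold set* $\mathcal T(b)$ consists of the numbers below $\Sigma_2(b)$ of the form $\sum_{b'\in\mathcal A}\lambda_{b'}$. Here $\mathcal A$ is a partition of $b$ into at least two clusters and $\lambda_{b'}\in\mathcal E(b')$. This set is countable. It is closed because, by (2.1), each $\lambda_{b'}$ stays in a compact subset of $[e(b'),\Sigma_2(b'))$ when the sum stays in a compact subset of $[e(b),\Sigma_2(b))$. The set $\mathcal E(b)$ is defined in Lemma 4.3 for neutral $b$ and in Section 5 for charged $b$.

From now on we assume that these sets have been constructed, and that the theorem holds with $\mathcal T=\mathcal T(b)$, for all proper subsystems $b$. By (1.6), such a subsystem has pure point spectrum below $\Sigma_1(b)$. Hence
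$$\operatorname{spec}H^b\cap(-\infty,\Sigma_1(b))\subset\mathcal E(b). \tag{2.2}$$

Let $\psi_t=e^{-itH}\psi$, and let $B$ select a band $E$ of bound states of a neutral cluster $a$. Projecting the Schrödinger equation on this band gives the reduced equation
$$i\partial_tB\psi_t=\big(E(|K|)+H^S\big)B\psi_t+BI_a\psi_t,\qquad I_a=H-H_a. \tag{2.3}$$
Here $K$ is conjugate to the position $X$ of the cluster. All other components of $\psi_t$ enter only through the last term. About this term we use only that it is bounded in time and concentrated near the particles of $S$.

**Remark 2.1.** The idea is as follows. Suppose that $\psi$ is orthogonal to the outgoing scattering states. Then the part of $B\psi_t$ far from $S$ was emitted near a particle of $S$ in the past, and will be absorbed near a particle of $S$ in the future. It must therefore travel along a line joining two of these particles. In time $T$ the particles of $S$ move much less than $T^{1/2}$ (Section 3). A wave emitted from finitely many discs of such a size cannot be concentrated in a few directions (Section 4.1). Hence the far part is small (Section 4.3). It follows that all particles stay together, so $\psi$ is a combination of bound states (Section 5).

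The geometric scheme goes back to Enss [10]. Pairing the Duhamel formula from the future with the one from the past is the "double Duhamel" argument of Tao [11]. There the pairing is controlled by dispersive decay in dimension at least five. Here that decay is replaced by Lemma 4.2.

We write $F(\Gamma)$ for the indicator function of $\Gamma$, or for a spectral projection. The symbol $O(R^{-\infty})$ means $O(R^{-M})$ for every $M$. For a configuration $x$:

- $\operatorname{diam}_b$ is the diameter of the cluster $b$;
- $d_{\mathcal A}$ is the least distance between particles in different clusters of $\mathcal A$;
- $d_a=d_{\{a,S\}}$.

## 3 Confinement of the charged clusters

For a cluster $b$ put
$$\Pi_b=\sum_{j\in b}\pi_j,\qquad Z_b=\sum_{j\in b}q_jx_j,\qquad K_b=\Pi_b+Z_b^\perp. \tag{3.1}$$
The components of the pseudomomentum $K_b$ commute with all $\pi_j$ and with $H^b$. They generate the magnetic translations of $b$.

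Let $X$ be the position of one particle of $b$, and let $z=(x_j-X)_{j\in b}$. Multiplication by $\exp\big(\frac i2X\cdot(\sum_j q_jz_j)^\perp\big)$ transforms $K_b$ into $-i\nabla_X+\frac12q_bX^\perp$. This gives the separation of the centre of mass [1], in two forms.

- If $b$ is charged, then $H^b=1\otimes h^b$ in a tensor factorization in which $K_b$ acts on the first factor and functions of $z$ act on the second. For $f\in C_0^\infty(\mathbb R)$, the operator $F(\operatorname{diam}_b\le R)f(h^b)$ is compact.
- If $b$ is neutral, then $K=K_b=-i\nabla_X$ and $H^b=\int^\oplus h(K)\,dK$. The forms of $h(K)$ have a common domain in $L^2(dz)$ and are polynomials in $K$. The operator $F(\operatorname{diam}_b\le R)f(h(K))$ is compact. By rotation invariance, $h(K)$ depends only on $|K|$ up to unitary equivalence.

We shall often use the following bound, for self-adjoint $A$ and bounded $W$:
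$$\|F(A\in J)\,W\,F(A\in J')\|\le C_M\|\operatorname{ad}_A^MW\|\operatorname{dist}(J,J')^{-M}. \tag{3.2}$$
To see it, put $R=\operatorname{dist}(J,J')$ and average $e^{isA/R}We^{-isA/R}$ against the Fourier transform of a cutoff supported in $(-1,1)$ and equal to $1$ near $0$. The average has no matrix elements between $J$ and $J'$. By Taylor's formula it differs from $W$ by at most the right side of (3.2).

For $\rho\geq1$ define the *tail* $V_{ij}^\rho(x)=V_{ij}(x)\omega(|x|/\rho)$. Here $\omega$ is smooth with values in $[0,1]$, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$.

**Lemma 3.1.** *Let $\tilde H,\tilde H'$ be obtained from some $H^b$ by replacing some potentials by their tails or by $0$. Let $f\in C_0^\infty(\mathbb R)$. The following hold uniformly in $\rho$.*

*(i) $\|F(\Gamma)e^{-it\tilde H}f(\tilde H)F(\Gamma')\|\le C_M\langle t\rangle^{M+2}\operatorname{dist}(\Gamma,\Gamma')^{-M}$.*

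*(ii) If the total potentials of $\tilde H$ and $\tilde H'$ differ by at most $\eta$ in the $R$-neighbourhood of $\Gamma$, then*
$$\|(f(\tilde H)-f(\tilde H'))F(\Gamma)\|\le C\eta+O(R^{-\infty}).$$

*(iii) Let $A$ be a real Lipschitz function of $x$. Alternatively, let $A$ be a component of $\Pi_{b'}$, where all potentials linking $b'$ to the other particles have been replaced. Suppose that $f_1\in C_0^\infty$, $f_1f=f$ and $\|F(|A|\ge R)f_1(\tilde H)\|\to0$ as $R\to\infty$. Then $\|F(|A|\ge R)f(\tilde H)\|=O(R^{-\infty})$.*

*Proof.* For $A$ as in (iii), the map $s\mapsto e^{isA}\tilde He^{-isA}$ is smooth with values in the bounded operators $\mathcal Q\to\mathcal Q^*$. Hence $\|\operatorname{ad}_A^M(\tilde H-w)^{-1}\|\le C|\operatorname{Im}w|^{-M-1}$ for bounded $w$. The Helffer–Sjöstrand formula then gives $\|\operatorname{ad}_A^Mf(\tilde H)\|\le C\|f\|_{C^{M+2}}$, for $f$ supported in a fixed compact set.

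Taking $A=\operatorname{dist}(\cdot,\Gamma')$ in (3.2) proves (i).

For (ii), insert the resolvent identity in the Helffer–Sjöstrand formula. The part of $\tilde H-\tilde H'$ inside the neighbourhood contributes $C\eta$. The rest contributes $O(R^{-\infty})$, by (1.4) and by (3.2) applied to the resolvent.

For (iii), put $n(R)=\|F(|A|\ge R)f(\tilde H)\|$. Writing $f=f_1f$ and using (3.2), we get $n(2R)\le o(1)\,n(R)+O(R^{-\infty})$. Iteration gives the claim. $\square$

The next lemma is a quantum counterpart of the displacement bounds for point vortices without neutral subclusters [12, 13].

**Lemma 3.2.** *Let $S$ be a cluster, $g\in C_0^\infty((-\infty,\Sigma_1(S)))$ and $\epsilon>1/(2+\mu)$. Then*
$$\|F(\Gamma)e^{-itH^S}g(H^S)F(\Gamma')\|\le C_M\rho^{-M}\quad\text{whenever}\quad\operatorname{dist}(\Gamma,\Gamma')\ge\rho\ge\langle t\rangle^\epsilon. \tag{3.3}$$

*Proof.* Fix $\tau$ with $1/\epsilon<\tau<2+\mu$, and let $\rho$ be large. For a partition $\mathcal A$ of $S$, let $H_{\mathcal A}^\rho$ be $H^S$ with the intercluster potentials replaced by their tails. Put $U_{\mathcal A}(t)=e^{-itH_{\mathcal A}^\rho}g(H_{\mathcal A}^\rho)$.

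We claim that there is a constant $c_{\mathcal A}$, independent of $g$, such that
$$\|F(Q)U_{\mathcal A}(t)F(Q')\|=O(\rho^{-\infty}) \tag{3.4}$$
uniformly for $|t|\le\rho^\tau$ and for unit cubes $Q,Q'$ at distance at least $c_{\mathcal A}\rho$.

By Lemma 3.1(i) for very distant cubes and the Schur test, (3.4) extends to arbitrary sets at distance at least $(c_{\mathcal A}+1)\rho$. For the trivial partition this gives (3.3), after rescaling $\rho$.

We prove the claim by induction from finer to coarser partitions. If $\mathcal A$ has a neutral cluster, then $H_{\mathcal A}^\rho\ge\Sigma_1(S)-C\rho^{-\mu}$, so $U_{\mathcal A}=0$. Suppose therefore that all its clusters are charged.

I. *The centres of charge move little.* Let $b\in\mathcal A$, and let $A$ be a component of $K_b$. Only the tails fail to commute with $A$, so $\|\operatorname{ad}_A^kH_{\mathcal A}^\rho\|\le C_k\rho^{-1-\mu}$ for $k\ge1$. Duhamel's formula gives
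$$\|\operatorname{ad}_A^kU_{\mathcal A}(t)\|\le C_k(1+|t|\rho^{-1-\mu})^k.$$
Since $\tau<2+\mu$, (3.2) shows that $U_{\mathcal A}(t)$ is $O(\rho^{-\infty})$ between spectral sets of $A$ at distance $\rho$.

Let $A'$ be the same component of $\Pi_b$. Since $A'f_1(H^\rho_{\mathcal A})$ is bounded, Lemma 3.1(iii) gives $F(|A'|>\rho)g(H_{\mathcal A}^\rho)=O(\rho^{-\infty})$.

The operators $A$ and $A'$ commute, and $A-A'$ is a component of $Z_b^\perp$. Hence (3.4) holds whenever the ranges of a component of $Z_b$ on $Q$ and on $Q'$ are at distance at least $3\rho$.

II. *One of the cubes contains a stretched cluster.* Let $c'$ be the largest constant of the strictly finer partitions, and put $L=N(2c'+10)$. Suppose that $\operatorname{diam}_b\ge L\rho$ at a point of $Q'$, for some $b\in\mathcal A$. At that point $b$ splits into two parts at distance at least $L\rho/N$. Let $\mathcal A'$ be the corresponding refinement.

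The operators $H_1=H_{\mathcal A}^\rho$ and $H_2=H_{\mathcal A'}^\rho$ have the same potential in the $(c'+3)\rho$-neighbourhood of $Q'$. Choose $g_1$ supported below $\Sigma_1(S)$ with $g_1g=g$. By the induction hypothesis, $e^{-isH_2}g_1(H_2)F(Q')$ is $O(\rho^{-\infty})$ outside the $(c'+1)\rho$-neighbourhood of $Q'$. Therefore, modulo $O(\rho^{-\infty})$,
$$U_{\mathcal A}(t)F(Q')\equiv g(H_1)e^{-itH_1}g_1(H_2)F(Q')\equiv g(H_1)e^{-itH_2}g_1(H_2)F(Q')\equiv U_{\mathcal A'}(t)F(Q').$$
The first and last steps use Lemma 3.1(ii). The middle step uses Duhamel's formula and (1.4).

Thus (3.4) holds for this pair of cubes if $c_{\mathcal A}\ge c'$. Taking adjoints covers the case where the stretched cluster is in $Q$.

III. *All clusters have diameter less than $L\rho$ on both cubes.* Then $|x_j-Z_b/q_b|\le CL\rho$ for $j\in b\in\mathcal A$. If $c_{\mathcal A}$ is large enough, Step I applies. $\square$

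## 4 Study of the reduced equation (2.3)

### 4.1 Waves emitted near finitely many points (a digression)

This subsection concerns a single free particle. Fix an integer $n$, a Hilbert space $\mathfrak h$ and $\epsilon\in(0,1/2)$. For $T\ge1$ put
$$\sigma=\tfrac14\big(\tfrac12-\epsilon\big),\qquad\ell=T^\epsilon,\qquad\alpha_0=T^{\sigma-1/2},\qquad\mathbf n_\theta=(\cos\theta,\sin\theta).$$

The first lemma is an inequality of Nikolskii type, in the spirit of the Turán–Nazarov lemma [14]. Uncertainty principles for the far fields of well separated sources were obtained in [15]. We need an estimate with no condition on the separation.

**Lemma 4.1.** *Let $G(\theta)=\sum_{j=1}^ne^{-i\xi_j\cdot\mathbf n_\theta}G_j(\theta)$, where $\xi_j\in\mathbb R^2$, and the $G_j$ are periodic $\mathfrak h$-valued functions with $\|G_j^{(k)}(\theta)\|\le C_k\ell^k\Lambda$ for all $k$. Then*
$$\int_{|\theta-\theta_0|\le2\alpha_0}\|G\|^2d\theta\le CT^{-\sigma}\int_0^{2\pi}\|G\|^2d\theta+CT^{-5}\Lambda^2, \tag{4.1}$$
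*with $C$ independent of $\xi_j$, $\theta_0$, $T$ and $\Lambda$.*

*Proof.* We may take $T$ large. For $\alpha>0$ put
$$a_j=-\alpha\,\xi_j\cdot\mathbf n_{\theta_0}^\perp,\qquad b_j=\alpha^2\xi_j\cdot\mathbf n_{\theta_0},\qquad o_{ij}(\alpha)=|a_i-a_j|+|b_i-b_j|.$$
Then $o_{ij}(\lambda\alpha)\ge\lambda\,o_{ij}(\alpha)$ for $\lambda\ge1$.

Let $\gamma=\sigma/n^2$. For each pair, the values of $\log\alpha$ with $T^{-\gamma}<o_{ij}<T^\gamma$ fill an interval of length at most $2\gamma\log T$. There are fewer than $n^2/2$ pairs. So we can choose $\alpha\in[\alpha_0T^\sigma,\alpha_0T^{2\sigma}]$ such that every pair satisfies $o_{ij}\le T^{-\gamma}$ or $o_{ij}\ge T^\gamma$. Note that $\alpha\ell\le T^{-\sigma}$. By the triangle inequality, $o_{ij}\le T^{-\gamma}$ is an equivalence relation.

Put $\theta=\theta_0+\alpha v$ with $|v|\le1$. Up to a constant, the $j$-th phase is
$$\varphi_j(v)=a_j\frac{\sin\alpha v}{\alpha}+b_j\frac{1-\cos\alpha v}{\alpha^2}.$$

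If $i$ and $j$ are equivalent, the $k$-th derivative of $\varphi_i-\varphi_j$ is $O(T^{-\gamma k/2})$ for $k\geq1$. Hence the $k$-th derivative in $v$ of $e^{i(\varphi_i-\varphi_j)}G_i$ is $O(T^{-\gamma k/2}\Lambda)$. Taylor's formula gives
$$G=\sum_j{}'\,e^{i\varphi_j(v)}p_j(v)+O(T^{-3}\Lambda).$$
The sum runs over representatives of the classes, and the $p_j$ are polynomials whose degree is bounded in terms of $\gamma$. All the usual norms on such polynomials are equivalent. We write $\|p_j\|_2$ for the norm in $L^2(-1,1;\mathfrak h)$.

For two different representatives let $\Phi=\varphi_i-\varphi_j$, with coefficients $a=a_i-a_j$ and $b=b_i-b_j$. If $|a|\ge4|b|$, then $|\Phi'|\ge|a|/2$ and $|\Phi''|\le|a|$. Otherwise $|\Phi''|\ge|b|/2$. Integration by parts in the first case, and van der Corput's lemma in the second, give
$$\Big|\int_{-1}^1e^{i\Phi}\langle p_j,p_i\rangle\,dv\Big|\le CT^{-\gamma/2}\|p_i\|_2\|p_j\|_2.$$
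The terms of the sum are thus almost orthogonal, and
$$\sup_{|v|\le1}\|G\|^2\le C\sum_j{}'\|p_j\|_2^2+CT^{-6}\Lambda^2\le\frac C\alpha\int_0^{2\pi}\|G\|^2d\theta+CT^{-6}\Lambda^2.$$
Multiplying by $4\alpha_0$ proves (4.1). $\square$

Let $E$ be a smooth real function with $E'\ne0$ on an open interval $I\subset(0,\infty)$, and let $\zeta\in C_0^\infty(I)$ be real. We write $E$ and $\zeta$ also for the operators $E(|K|)$ and $\zeta(|K|)$ in $L^2(\mathbb R^2;\mathfrak h)$, where $K=-i\nabla_X$.

Fix points $y_1,\dots,y_n\in\mathbb R^2$, and let $\delta(X)=\min_j|X-y_j|$. A *wave emitted during the interval $J$* is a vector
$$u=\int_Je^{isE}\zeta\,\phi(s)\,dm(s),$$
where $m$ is a finite positive measure and each $\phi(s)$ is supported in $\{\delta\le\ell\}$. Its *strength* is $\Lambda=\int_J\|\phi(s)\|\,dm(s)$.

**Lemma 4.2.** *Let $u,u'$ be waves of strengths $\Lambda,\Lambda'$, emitted during intervals at distance at least $T$. Then*
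$$|\langle u,u'\rangle|\le CT^{-\sigma/2}\big(\|u\|^2+\|u'\|^2\big)+CT^{-3}\big(\Lambda^2+\Lambda'^2\big), \tag{4.2}$$
*with $C$ independent of $T$ and of the points $y_j$.*

*Proof.* Again take $T$ large. Write $K=r\mathbf n_\theta$. Consider the directions of the nonzero vectors $y_i-y_j$. Choose $\beta(\theta)\in[0,1]$ equal to $1$ within $\alpha_0$ of these directions, supported within $2\alpha_0$ of them, and with $|\beta^{(k)}|\le C_k\alpha_0^{-k}$.

For $|s|\ge T$, the kernel of $e^{isE}\zeta^2(1-\beta)$ is an oscillatory integral with phase $(X-X')\cdot K+sE(|K|)$. Let $|X-y_i|\le\ell$ and $|X'-y_j|\le\ell$. On the support of the amplitude, the gradient of the phase has length at least
$$c|s|\alpha_0-2\ell\ge c'|s|\alpha_0.$$
This is seen by taking its component orthogonal to $y_i-y_j$, and is obvious if $y_i=y_j$. The higher derivatives of the phase are $O(|s|)$. Each integration by parts therefore gains a factor $C(|s|\alpha_0^2)^{-1}\le CT^{-2\sigma}$. Consequently
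$$|\langle u,(1-\beta)u'\rangle|=O(T^{-\infty})\Lambda\Lambda'.$$

Next, split $\phi(s)$ into pieces supported in the $n$ discs $|X-y_j|\le\ell$. This gives
$$\hat u(r\mathbf n_\theta)=\zeta(r)\sum_je^{-iry_j\cdot\mathbf n_\theta}G_j(r,\theta),\qquad\|\partial_\theta^kG_j\|\le C_k\ell^{k+1}\Lambda.$$
Apply Lemma 4.1 for each $r$ and each of the at most $n^2$ directions, and integrate over $r$. We obtain
$$\|\beta u\|^2\le CT^{-\sigma}\|u\|^2+CT^{-4}\Lambda^2.$$
Finally, $2|\langle\beta u,u'\rangle|\le T^{\sigma/2}\|\beta u\|^2+T^{-\sigma/2}\|u'\|^2$. $\square$

We also need the local smoothing estimate
$$\Big\|\int e^{isE}\zeta\,F(\delta\le\rho)\phi(s)\,ds\Big\|\le C\rho^{1/2}\Big(\int\|\phi(s)\|^2ds\Big)^{1/2}, \tag{4.3}$$
valid for arbitrary $\phi$. To prove it, use a partition of unity in $K$ to reduce to the case where $K^1\mapsto E$ (or $K^2\mapsto E$) is a change of variables. Plancherel's theorem then gives $\iint\|(e^{-isE}\zeta v)(X)\|^2dX^2ds\le C\|v\|^2$ for every $X^1$. Integrate in $X^1$ over $n$ intervals of length $2\rho$ and take adjoints.

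### 4.2 The channels of a neutral cluster

**Lemma 4.3.** *Let $a$ be neutral, possibly the whole system, and put $\mathcal O=(-\infty,\Sigma_2(a))\setminus\mathcal T(a)$.*

*(i) For $f\in C_0^\infty(\mathcal O)$, one has $\|F(\operatorname{diam}_a\ge R)f(H^a)\|=O(R^{-\infty})$.*

*(ii) There is a set $\mathcal E(a)$, the union of $\mathcal T(a)$ and a locally finite subset of $\mathcal O$, with the following property. Every point of $\mathcal O\setminus\mathcal E(a)$ has a neighbourhood such that, for smooth $f$ supported in it, $f(H^a)$ is a finite sum of operators $\zeta(|K|)P(K)$. In each term:*

- *$\zeta\in C_0^\infty(I)$ for an open interval $I\subset(0,\infty)$;*
- *$P(K)$ is a smooth family of orthogonal projections, defined for $|K|\in I$;*
- *$h(K)P(K)=E(|K|)P(K)$, where $E$ is smooth, $E'\ne0$ and $E(I)\subset\mathcal O\setminus\mathcal E(a)$.*

*In particular, $H^a$ is absolutely continuous on $\mathcal O\setminus\mathcal E(a)$.*

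*Proof.* (i) Let $\mathcal A=\{b',b''\}$ be a partition of $a$. Suppose that $\lambda'+\lambda''<\Sigma_2(a)$, with $\lambda'\in\operatorname{spec}H^{b'}$ and $\lambda''\in\operatorname{spec}H^{b''}$.

If $\lambda'\ge\Sigma_1(b')$, then $\lambda'+\lambda''\ge e(b)+e(a\setminus b)$ for some neutral $b\subset b'$. This is at least $\Sigma_2(a)$, since $a\setminus b$ is neutral too. Hence $\lambda'<\Sigma_1(b')$, and likewise $\lambda''<\Sigma_1(b'')$. By (2.2), $\lambda'+\lambda''\in\mathcal T(a)$. Thus $f(H_{\mathcal A})=0$.

The set $\{\operatorname{diam}_a\ge R\}$ is covered by the sets $\{d_{\mathcal A}\ge R/N\}$ for these partitions. By Lemma 3.1(ii), the norm in (i) tends to zero for every $f\in C_0^\infty(\mathcal O)$. Now apply Lemma 3.1(iii).

(ii) By norm continuity in $K$, the bound (i) holds in every fibre. So $f(h(K))$ is compact, and $h(K)$ has discrete spectrum in $\mathcal O$.

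Since $K=\Pi_a+(\sum_j q_jz_j)^\perp$, (i) also shows that $|K|f(H^a)$ is bounded. Hence, for compact $\Delta\subset\mathcal O$, the set
$$\{(r,\lambda):\ r\ge0,\ \lambda\in\Delta\cap\operatorname{spec}h(r\mathbf n_0)\}$$
is compact. By analytic perturbation theory [16, Ch. VII], it is covered by finitely many analytic arcs $\lambda=E(r)$.

Add to $\mathcal T(a)$ the values of these arcs at $r=0$, their critical values, and their values at points where distinct arcs meet. There are finitely many such values in $\Delta$; a constant arc contributes one. Any other level is crossed by finitely many arcs, transversally and at distinct points $r>0$. The Riesz projections of $h(K)$ near these points are the required $P(K)$. $\square$

If the whole system is neutral, this proves Theorem 1.1. Indeed, a proper neutral cluster then has a neutral complement, so that $\mathcal H_a=\{0\}$, and the remaining wave operator is the identity. **From now on the whole system is charged**, and $\mathcal T$ is its threshold set.

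Let $a$ be neutral, with complement $S$. A *channel cutoff* is an operator
$$B=\zeta(|K|)P(K)\,g(H^S),\qquad g\in C_0^\infty((-\infty,\Sigma_1(S))),$$
with $\zeta$ and $P$ as in Lemma 4.3. It satisfies $H_aB=(E+H^S)B$. We choose real $\zeta_1,g_1$ of the same kind with $\zeta_1\zeta=\zeta$ and $g_1g=g$, and denote the corresponding cutoff by $B_1$.

**Corollary 4.4.** *For $f\in C_0^\infty((-\infty,\Sigma)\setminus\mathcal T)$, there is a finite sum of self-adjoint channel cutoffs such that $f(H_a)=f(H_a)\sum_k B^{(k)}$.*

*Proof.* Consider the compact set of pairs $(\lambda',\lambda'')\in\operatorname{spec}H^a\times\operatorname{spec}H^S$ with $\lambda'+\lambda''\in\operatorname{supp}f$. By (2.1), $\lambda'<\Sigma_2(a)$ and $\lambda''<\Sigma_1(S)$. By (2.2), $\lambda''\in\mathcal E(S)$, and therefore $\lambda'\notin\mathcal E(a)$. Take $g=1$ on the values of $\lambda''$. Apply Lemma 4.3(ii) to a partition of unity on the values of $\lambda'$. $\square$

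Put $\nu=1+\mu$ and $\delta=\min_{j\in S}|X-x_j|$, where $X$ is the position of the distinguished particle of $a$.

**Lemma 4.5.** *For every channel cutoff, $\|\langle\delta\rangle^\nu BI_au\|\le C\|u\|_{\mathcal Q}$. The same holds for $e^{isH_a}B$, locally uniformly in $s$.*

*Proof.* Let $w=\langle\delta\rangle^\nu\langle z\rangle^{-\nu}$. Where $\delta\ge2|z|+2$, the mean value theorem together with (1.2) and (1.3) gives $|I_a|\le C\langle z\rangle\delta^{-\nu}$. Elsewhere $w$ is bounded. By (1.4), $wI_a:\mathcal Q\to\mathcal Q^*$ is bounded.

Since $\nabla\log w$ is bounded, $w(H_a+c)^{-1}w^{-1}:\mathcal Q^*\to\mathcal Q$ is bounded for large $c$. Moreover, $B(H_a+c)$ is a sum of two channel cutoffs. It therefore suffices to prove that $\langle\delta\rangle^\nu B\langle z\rangle^\nu\langle\delta\rangle^{-\nu}$ is bounded in $\mathcal H$.

Choose $f\in C_0^\infty(\mathcal O)$ equal to $1$ on $E(\operatorname{supp}\zeta)$, and write
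$$B\langle z\rangle^\nu=\zeta P\cdot g(H^S)\cdot f(H^a)\langle z\rangle^\nu.$$
The first factor is a convolution in $X$ with a rapidly decreasing operator-valued kernel. The blocks of the other two factors between unit cubes decrease rapidly with the distance, by Lemmas 3.1(i) and 4.3(i). The weight $\delta$ is Lipschitz and depends only on $X$ and the positions in $S$. By the Schur test, each factor stays bounded after conjugation by $\langle\delta\rangle^\nu$.

Finally, $e^{isH_a}B$ is again a channel cutoff, with complex $\zeta$ and $g$ depending smoothly on $s$. $\square$

**Lemma 4.6.** *The limits $\Omega_a^\pm$ exist on the closed span of the ranges of the channel cutoffs, which contains $\mathcal H_a$. For each sign, their ranges are mutually orthogonal and lie in the absolutely continuous subspace of $H$. For $\psi\in\operatorname{Ran}\Omega_a^\pm$ and every $R$,*
$$\|F(d_a\le R)\psi_t\|\to0\qquad(t\to\pm\infty). \tag{4.4}$$

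*Proof.* The span contains $\mathcal H_a$ by (2.1) and Lemma 4.3.

Let $u$ have compact support, and put $u_t=e^{-itH_a}Bu$. Up to $O(|t|^{-\infty})$, this vector is supported where $|x_j|\le|t|^{1/2}$ for all $j\in S$, by Lemma 3.2, and where $|X|\ge c|t|$, by non-stationary phase. Since $u_t=B_1u_t$, the adjoint of Lemma 4.5 gives
$$\|(H+c)^{-1/2}I_au_t\|\le C\|\langle\delta\rangle^{-\nu}u_t\|=O(|t|^{-\nu}).$$
By Cook's argument, $(H+c)^{-1/2}e^{itH}u_t$ converges. Since $e^{itH}u_t$ is bounded in $\mathcal Q$, it converges in $\mathcal H$ as well.

By Lemma 4.3(i), the diameter of $a$ stays bounded in probability. So the particles of $a$ are asymptotically at distance of order $|t|$ from the origin, and those of $S$ at distance $o(|t|)$. This proves (4.4) and the orthogonality.

On the span, $H^a$ is absolutely continuous and $H^S$ is pure point. Absolute continuity of the ranges follows from the intertwining property. $\square$

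### 4.3 States which do not radiate

Fix a compact interval $\Delta\subset(-\infty,\Sigma)\setminus\mathcal T$. Let $\mathcal K$ be the space of vectors in $\operatorname{Ran}1_\Delta(H)$ which are orthogonal to every $\Omega_a^+\mathcal H_a$. For a set $\Gamma$ of configurations put
$$[\Gamma]=\sup_{\psi\in\mathcal K,\ \|\psi\|\le1}\ \limsup_{t\to+\infty}\|F(\Gamma)\psi_t\|.$$
This quantity is subadditive in $\Gamma$. Fix also a real $f\in C_0^\infty((-\infty,\Sigma)\setminus\mathcal T)$ equal to $1$ on $\Delta$.

**Proposition 4.7.** *For every neutral cluster $a$, $[d_a>R]\to0$ as $R\to\infty$.*

*Proof.* By Lemma 3.1(ii), $\|F(d_a>R)(f(H)-f(H_a))\|\to0$. Since $d_a\le\delta$, Lemma 3.1(i) gives $\|F(d_a>R)f(H_a)F(\delta\le R/2)\|\to0$. By Corollary 4.4, it therefore suffices to show that
$$\sup_{\psi\in\mathcal K,\ \|\psi\|\le1}\ \limsup_{t\to+\infty}\|F(\delta>R)B\psi_t\|\to0\qquad(R\to\infty) \tag{4.5}$$
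for each self-adjoint channel cutoff $B$. We may assume $\|B\|\le1$. Below, the constants do not depend on $\psi$ or $t$.

I. *The equation.* For fixed $t>0$ put $\chi(s)=e^{isH_a}B\psi_{t+s}$, so that $\|\chi(s)\|\le1$. For every $v$,
$$\lim_{s\to+\infty}\langle v,e^{isH_a}B\psi_s\rangle=\langle\Omega_a^+Bv,\psi\rangle=\langle\Omega_a^+1_\Delta(H_a)Bv,\psi\rangle=0. \tag{4.6}$$
Hence $\chi(s)\to0$ weakly as $s\to+\infty$. By (2.3),
$$\chi'(s)=e^{isE}\zeta_1\,\phi(s),\qquad\phi(s)=-ie^{isH^S}g_1(H^S)BI_a\psi_{t+s}.$$

Choose $\epsilon$ with $1/(1+2\mu)<\epsilon<1/2$. Since $\mu\le1$, we also have $\epsilon>1/(2+\mu)$. Lemma 4.5 gives $\|\phi(s)\|\le C$ and
$$\|F(\delta>\rho)\phi(s)\|\le C\rho^{-\nu}\qquad\text{for }|s|\le2T,\ \rho\ge T^\epsilon,\ T\geq 1. \tag{4.7}$$
Indeed, the part of $BI_a\psi_{t+s}$ in $\{\delta>\rho/2\}$ has norm $O(\rho^{-\nu})$. The other part contributes $O(\rho^{-\infty})$, by Lemma 3.2 applied at fixed $X$ with an exponent slightly smaller than $\epsilon$.

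The positions $(x_j)_{j\in S}$ commute with $E$ and $\zeta_1$. They are thus parameters, and Section 4.1 applies at each of their values, with $\mathfrak h=L^2(dz)$.

II. *Almost orthogonality.* For an interval $J\subset[-2T,2T]$ put $\chi(J)=\int_J\chi'(s)\,ds$. As a difference of two values of $\chi$, it satisfies $\|\chi(J)\|\le2$. Let
$$u_J=\int_Je^{isE}\zeta_1F(\delta\le T^\epsilon)\phi(s)\,ds.$$
Apply (4.3) and (4.7) on dyadic shells in $\delta$. This gives
$$\|\chi(J)-u_J\|\le C\sum_{\rho=2^kT^\epsilon,\ k\geq0}\rho^{1/2}\,T^{1/2}\rho^{-\nu}\le CT^{1/2-\epsilon(1/2+\mu)}.$$
The last exponent is negative. In particular $\|u_J\|\le C$.

Now integrate (4.2) over the parameters. The squared strength of $u_J$ integrates to at most $CT^2$. So there is $\kappa>0$ such that
$$|\langle\chi(J),\chi(J')\rangle|\le CT^{-\kappa}\qquad\text{if }J,J'\subset[-2T,2T],\ \operatorname{dist}(J,J')\ge T. \tag{4.8}$$

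If $v$ is supported in $\{\delta\le T^\epsilon\}$, then $\zeta_1v$ is a wave emitted at the single time $0$. Since $\zeta_1\chi=\chi$, the same argument gives
$$\|F(\delta\le T^\epsilon)\,\chi([T,2T])\|\le CT^{-\kappa}. \tag{4.9}$$

III. *Future against past.* Let $T_0\ge1$ and $T_k=2^kT_0$. By (4.6),
$$\chi(T_0)=-\sum_{k\ge0}\chi([T_k,2T_k])$$
in the weak sense. Then (4.9) gives
$$\|F(\delta\le T_0^\epsilon)\chi(T_0)\|\le CT_0^{-\kappa}. \tag{4.10}$$

Next write $\chi(0)=\chi(-t)+\chi([-t,0])$. For each $k$, split $[-t,0]$ into its intersections with $[-T_k,0]$ and with the intervals $[-2T_l,-T_l]$, $l\ge k$. By (4.8),
$$|\langle\chi(T_0),\chi([-t,0])\rangle|\le C\sum_{k\ge0}\Big(T_k^{-\kappa}+\sum_{l\ge k}T_l^{-\kappa}\Big)\le CT_0^{-\kappa}.$$
Moreover,
$$\langle\chi(T_0),\chi(-t)\rangle=\langle e^{i(t+T_0)H_a}B\psi_{t+T_0},B\psi\rangle,$$
which tends to $0$ as $t\to\infty$ by (4.6). Hence
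$$|\langle\chi(T_0),\chi(0)\rangle|\le CT_0^{-\kappa}+o(1)\qquad(t\to\infty). \tag{4.11}$$

IV. *Conclusion.* Put $M_t(R)=\|F(\delta>R)\chi(0)\|^2$, and let $R=T_0^\epsilon<R'$. By Lemma 4.5,
$$\|F(\delta>R')\chi([0,T_0])\|\le C(T_0)R'^{-\nu}.$$
Pair the identity $\chi(0)=\chi(T_0)-\chi([0,T_0])$ with $F(\delta>R)\chi(0)$. Using (4.10) and (4.11), we get
$$M_t(R)\le CR^{-\kappa/\epsilon}+2\sqrt{M_t(R)-M_t(R')}+C(T_0)R'^{-\nu}+o(1). \tag{4.12}$$

Given $\eta>0$, take an integer $k\ge\eta^{-2}$. Choose $R_0<R_1<\dots<R_k$ successively, so that the first and third terms on the right of (4.12) are at most $\eta$ for each pair $(R,R')=(R_i,R_{i+1})$. This choice does not depend on $\psi$ or $t$.

Since $0\le M_t\le1$, for every $t$ there is an $i$ with $M_t(R_i)-M_t(R_{i+1})\le\eta^2$. Therefore
$$M_t(R_k)\le M_t(R_i)\le4\eta+o(1).$$
As $\chi(0)=B\psi_t$, this proves (4.5). $\square$

## 5 Completeness and the point spectrum

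It remains to deduce from Proposition 4.7 that the whole system stays together. For a partition $\mathcal A$ of the whole system into at least two clusters put
$$D_r=\{\operatorname{diam}_b\le r\text{ for all }b\in\mathcal A\},\qquad \Gamma_{\mathcal A}(r,R)=D_r\cap\{d_{\mathcal A}\ge R\}.$$

**Lemma 5.1.** *For fixed $r$, $[\Gamma_{\mathcal A}(r,R)]\to0$ as $R\to\infty$.*

*Proof.* If $\mathcal A$ has a neutral cluster, this follows from Proposition 4.7. Suppose that all its clusters are charged, and let $\eta>0$. By Proposition 4.7, choose $R_1$ such that $[\Gamma_1]\le\eta$, where $\Gamma_1=\bigcup_{a\ {\rm neutral}}\{d_a>R_1\}$.

Let $\Xi$ be the set of configurations in which no neutral $a\subset b\in\mathcal A$ is at distance greater than $R_1$ from $b\setminus a$. We claim that
$$F(\Xi)e^{-isH_{\mathcal A}}f(H_{\mathcal A})\to0\quad\text{strongly as }s\to+\infty. \tag{5.1}$$
By (2.1), on the range of $f(H_{\mathcal A})$ each cluster $b$ has energy below $\Sigma_2(b)$. So the induction hypothesis (1.6) applies to each tensor factor. Products of eigenvectors are annihilated by $f(H_{\mathcal A})$, because $f$ vanishes on $\mathcal T$. On every other component, (4.4) applies to one of the factors. This proves (5.1).

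In the factorization of Section 3, the operator in (5.1) acts only on the second factors, and $f(H_{\mathcal A})F(D_r)$ is compact on them. Hence we can fix $s$ such that
$$\|F(\Xi)e^{-isH_{\mathcal A}}f^2(H_{\mathcal A})F(D_r)\|\le\eta.$$

Let $\Gamma=\Gamma_{\mathcal A}(r,R)$ and $U=e^{-isH}f^2(H)$. For large $R$, Lemma 3.1(i) and (ii) give
$$\|F(d_{\mathcal A}\le R_1)UF(\Gamma)\|\le\eta,\qquad\|(U-e^{-isH_{\mathcal A}}f^2(H_{\mathcal A}))F(\Gamma)\|\le\eta.$$
The complement of $\Gamma_1$ lies in $\Xi\cup\{d_{\mathcal A}\le R_1\}$. Therefore $\|F(\Gamma_1^c)UF(\Gamma)\|\le3\eta$. Since $\psi_t=U^*\psi_{t+s}$, we conclude that $[\Gamma]\le3\eta+[\Gamma_1]\le4\eta$. $\square$

*Proof of Theorem 1.1.* Let $\eta>0$. By Lemma 5.1, choose $1=r_0<r_1<\dots<r_{N^2}$ such that
$$[\Gamma_{\mathcal A}(Nr_k,r_{k+1})]\le\eta\quad\text{for all }\mathcal A\text{ and }k.$$
For any configuration, one of the intervals $(r_k,r_{k+1})$ contains none of the pair distances. Join the particles which are at distance at most $r_k$. The connected components have diameters at most $Nr_k$ and mutual distances at least $r_{k+1}$. If the diameter of the whole configuration exceeds $Nr_{N^2}$, there are at least two components. So such configurations are covered by a number, depending only on $N$, of the sets $\Gamma_{\mathcal A}(Nr_k,r_{k+1})$.

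Taking $\eta$ small, we find $R$ with $[\operatorname{diam}>R]\le1/2$. Thus
$$\liminf_{t\to+\infty}\|F(\operatorname{diam}\le R)\psi_t\|\ge\tfrac12\|\psi\|\qquad\text{for all }\psi\in\mathcal K. \tag{5.2}$$

Recall that $H=1\otimes h$, and that $F(\operatorname{diam}\le R)f(h)$ is compact. Suppose that $\psi\in\mathcal K$ lies in the continuous subspace of $H$. By the RAGE theorem, the time average of $\|F(\operatorname{diam}\le R)\psi_t\|^2$ tends to zero. Then (5.2) forces $\psi=0$.

Since $\mathcal T$ is countable and closed, the intervals $\Delta$ exhaust the continuous subspace below $\Sigma$. This proves (1.6) for the sign $+$. The proof for the sign $-$ is the same with time reversed. The absence of singular continuous spectrum follows from (1.6) and Lemma 4.6.

Finally, every eigenvector of $H$ with eigenvalue in $\Delta$ belongs to $\mathcal K$, and so satisfies (5.2). By compactness, $h$ has only finitely many eigenvalues in $\Delta$, counted with multiplicity. The union of $\mathcal T$ and the eigenvalues of $H$ below $\Sigma$ is therefore countable and closed in $(-\infty,\Sigma)$. We take it as the set $\mathcal E$ of the whole system. This completes the induction. $\square$

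## 6 Concluding remarks

Below $\Sigma$, every state of the planar system is a superposition of bound states and of states in which one bound neutral cluster leaves the other particles behind. The proof uses no Mourre estimate and no information on the sign of the group velocity. Repeated collisions are excluded by diffraction. The condition $\mu>1/2$ allows the sources in (2.3) to be localized in discs of radius much smaller than $T^{1/2}$, and such sources cannot aim a wave at a target at distance $T$.

Three cases are left open.

1. We prove nothing above $\Sigma$ when $\Sigma$ is finite. The complement of a neutral cluster can then contain another moving cluster, so Lemma 3.2 no longer applies to it.

2. We do not treat three dimensions. There the spectrum of a charged cluster is continuous because of the motion along the field, and the bands of a neutral cluster can be embedded in the continuous spectrum of its fibres.

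3. We do not treat $\mu\le1/2$ or non-radial potentials. Rotation invariance is needed only for the description of the bands in Lemma 4.3, whose level curves enter Section 4.1 as circles.
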